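\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{maincor}{Corollary \ref{nonvan}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\hf}{\tfrac12}
\newcommand{\vep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\bd}{\mathbf d}

\title{The Third Moment of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter{Introduction}

\section{Moments and the Lindel\"of Hypothesis}

Much of what is known about the central value of an $L$-function has been learned by averaging. For a family $\mc F$ of $L$-functions of conductor about $C$, the Generalized Lindel\"of Hypothesis predicts that the $r$-th moment of the central values is $O(|\mc F|C^\vep)$. The conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} refine this to a main term and an error term with a power saving. Such formulas become harder to prove as $r$ and the degree of the $L$-functions grow.

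Third moments have been especially productive. For quadratic Dirichlet $L$-functions, which have degree one, an asymptotic formula is due to Soundararajan \cite{So}. It was sharpened by Diaconu, Goldfeld and Hoffstein \cite{DGH} and by Young \cite{Y3}. In degree two, upper bounds for cubic moments gave the Weyl bounds of Conrey and Iwaniec \cite{CI} and of Petrow and Young \cite{PY}. Hulse \cite{Hu} continued a family of triple shifted Dirichlet series in the hope of evaluating third moments of automorphic $L$-functions with a power saving, and he proposed applications to Rankin--Selberg convolutions.

We are concerned with these convolutions, which have degree four. Let $f$ be a holomorphic Hecke cusp eigenform for $SL_2(\mathbb Z)$ with normalized eigenvalues $A(n)$. Let $g$ be a newform of level $q$ and trivial character with normalized eigenvalues $\lambda_g(n)$. Then
\begin{equation}\label{RS}
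L(s,f\times g)=\zeta^{(q)}(2s)\sum_{n\ge1}\frac{A(n)\lambda_g(n)}{n^s}
\end{equation}
has conductor $q^2$, where $\zeta^{(q)}$ omits the Euler factors at $p\mid q$. Kowalski, Michel and VanderKam \cite{KMV} evaluated the second moment as $g$ varies in the level aspect, and deduced subconvexity and nonvanishing theorems. Hoffstein and Lee \cite{HLee} treat second moments by means of shifted Dirichlet series. As far as we know, the literature contains no asymptotic formula for a higher moment of $L(\hf,f\times g)$ with $f$ a fixed cusp form, even with an average over the level.

\section{Third Moments}

Fix an even integer $k\ge4$ and a function $\Phi\in C_c^\infty(0,\infty)$. Let $H_k^*(q)$ be the set of newforms of weight $k$, level $q$ and trivial character, with the harmonic weights $\omega_g=\Gamma(k-1)(4\pi)^{1-k}\|g\|^{-2}$. Let $f_1,f_2,f_3$ be holomorphic Hecke cusp eigenforms for $SL_2(\mathbb Z)$. They may have any weights and need not be distinct. We study
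\begin{equation}\label{moment}
\mc M(Q)=\sum_{q}\mu^2(q)\Phi\Big(\frac qQ\Big)\sum_{g\in H_k^*(q)}\omega_g\prod_{i=1}^3L(\hf,f_i\times g),
\end{equation}
a moment of total degree twelve. Write $L^*(1,f_i\times f_j)$ for the value of $L(s,f_i\times f_j)$ at $s=1$ if $f_i\ne f_j$, and for its residue there if $f_i=f_j$. Our main result is unconditional.

\begin{mainthm}
For every $\vep>0$,
\[
\mc M(Q)=Q\,P(\log Q)+O\big(Q^{19/20+\vep}\big),
\]
where $P$ is the polynomial given by \eqref{poly}. According as there are three, two or one distinct forms among the $f_i$, put $(\kappa,\mf g)=(3,1)$, $(4,\frac13)$ or $(6,\frac1{45})$. Then $P$ has degree at most $\kappa$, and its coefficient of degree $\kappa$ is
\[
\mf g\,E\prod_{i<j}L^*(1,f_i\times f_j)\int_0^\infty\Phi(y)\,dy,
\]
where $E>0$ is an absolutely convergent Euler product.
\end{mainthm}

The case $f_1=f_2=f_3$ is the third moment of $L(\hf,f\times g)$, and the constant $\frac1{45}$ is the one predicted for a symplectic family. The case of distinct forms gives the following.

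\begin{maincor}
There are $\gg Q^{2-\vep}$ newforms $g$ of weight $k$ and squarefree level in $[Q,2Q]$ for which $L(\hf,f_1\times g)$, $L(\hf,f_2\times g)$ and $L(\hf,f_3\times g)$ are all nonzero.
\end{maincor}

The whole family has about $Q^2$ members, so the exponent is best possible.

The proof begins with the Petersson formula, which produces Kloosterman sums to moduli $qc$. Since $q$ is being averaged, we can fix $c$ and sum over $q$ with the Kuznetsov formula of level $c$. This is the complementary level method of Baluyot, Chandee and Li \cite{BCL}, continued in \cite{CLL}. Those papers study low-lying zeros under the Generalized Riemann Hypothesis, and \cite{BCL} anticipates applications to high moments. An exchange of the same kind appears in the work of Deshouillers and Iwaniec \cite{DI} on exceptional eigenvalues. In our problem $c$ has size $Q^{1/2}$, so the off-diagonal terms form another third moment over a much smaller family. We derive this relation with Mellin transforms, in the spirit of Blomer and Khan \cite{BK}, using the Bessel test functions of \cite{BHM} with complex parameters.

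Two difficulties remain. The first is that we have no Riemann Hypothesis with which to bound the smaller family or to truncate the sieve for newforms. We prove instead a Lindel\"of-on-average bound for the fourth moment over all forms of bounded analytic conductor (Proposition \ref{fourth}). It comes from applying the exchange to itself after embedding the forms in a higher level. The embedding goes back to Iwaniec \cite{Iw87}, and the recursion is modelled on those of Heath-Brown \cite{HB} and Xiannan Li \cite{Li} for quadratic characters. Chandee and Li \cite{CL} obtained a bound of the same strength and degree in a different family, at special points.

The second difficulty is that the smaller family contains the $f_i$ themselves, whose convolutions have poles. When the $f_i$ coincide, these poles are large enough to spoil both estimates. We insert a Vandermonde factor in the approximate functional equation, after which only one variable at a time can meet a pole. Prescribing zeros of the weight is a familiar device (see \cite{Y4}), and this particular factor is suggested by the residue formulas of \cite{CFKRS}.

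\section{Future Research and Applications}

The average over $q$ is essential here. A Lindel\"of-on-average bound for the absolute third moment at a single level would give the Weyl bound for $L(\hf,f\times g)$, and we do not approach it. Our theorem gives no new subconvexity bound. Nor does it settle the question raised in \cite{Hu} of an asymptotic formula with a power saving for the Conrey--Iwaniec family, and the proof does not use the triple shifted series of that work.

We have not optimized the exponent $19/20$. Without the sieve for newforms of squarefree level, the off-diagonal terms have size $Q^{1/2+\vep}$. For the fourth moment, the exchange returns a family of the original size. This is enough for our upper bound, but a power saving there would require a new idea.

\chapter{The Spectral Expansion of the Level Average}

\section{The Spectrum}\label{spectrum}

Throughout, $\eta>0$ is a small fixed number used to position contours. The number $\vep>0$ is arbitrarily small, in particular compared with $\eta$, and $B$ is a large constant. Both may change from line to line. Implied constants and $B$ may depend on $\eta$, $\vep$, $k$, the $f_i$ and the fixed test functions. For a vector $s$ we put $\br s=1+\sum|s_i|$, and $\wt\Psi$ is the Mellin transform of $\Psi$.

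The letter $g$ now denotes any member of the following list. Each has a level $q_g$, a parameter $\nu_g$ and Hecke eigenvalues $\lambda_g(n)$.
\begin{itemize}
\item Holomorphic newforms of trivial character. Here $\nu_g+1$ is the weight.
\item Maass newforms of trivial character and eigenvalue $\frac14+t^2$. Here $\nu_g=2it$.
\item Eisenstein series $g=(\chi,t)$, with $\chi$ primitive of conductor $c_\chi$ and $t\in\mathbb R$. Here $q_g=c_\chi^2$, $\nu_g=2it$ and $\lambda_g(n)=\sum_{ab=n}\chi(a)\ol\chi(b)(b/a)^{it}$.
\end{itemize}
Sums over $g$ include the integral over $t$ in the last case. We put $\mc C_g=q_g\br{\nu_g}^2$.

By \cite{KS}, $|\lambda_g(n)|\le\tau(n)n^\theta$ with $\theta=7/64$, and a Maass form with real $\nu_g$ has $|\nu_g|\le2\theta$. For holomorphic forms Deligne's bound allows $\theta=0$. The function \eqref{RS} is entire unless $g=f$, in which case it has a simple pole at $s=1$. Its analytic conductor at $\hf+it$ is $\ll\mc C_g^2\br t^4$.

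We use the following description of the forms of level $M$. There is an orthonormal basis $\mc B(M)$ of the spectrum of $\Gamma_0(M)$ in which every element $F$ lies in the oldclass of some $g$ with $q_g\mid M$. Each oldclass has at most $\tau(M)$ elements, and we write $\nu_F=\nu_g$. The Fourier coefficients, normalized as in \eqref{kuz} below, satisfy
\begin{equation}\label{basis}
\rho_F(n)=\sum_{e\mid(n,M)}\xi_F(e)\lambda_g(n/e),\qquad \xi_F(e)\ll(M\br{\nu_g})^\vep(e/M)^{1/2}.
\end{equation}
If $g$ is cuspidal, one element $F$ of its oldclass is a multiple of $g$, and for this element
\begin{equation}\label{lower}
\rho_F(n)=\xi_F(1)\lambda_g(n),\qquad|\xi_F(1)|^2\gg(M\br{\nu_g})^{-\vep}M^{-1}.
\end{equation}
These statements follow from the explicit formulas in \cite[\S3]{BK} (see also \cite{BM}) and the standard bounds for $L$-functions on $\re s=1$ \cite{HL,Iw90}. In the Eisenstein case one removes the coprimality condition in those formulas by M\"obius inversion. The spectral large sieve \cite[Theorem 2]{DI} and \eqref{lower} give
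\begin{equation}\label{count}
\sum_{q_g\mid M,\ |\nu_g|\le T}1\ll(MT)^\vep MT^2\quad(T\ge1),\qquad\text{hence}\quad\sum_{\mc C_g\le Q}\mc C_g^{-1}\ll Q^{1+\vep}.
\end{equation}

The Kuznetsov formula \cite[Theorem 16.5]{IK} states that
\begin{equation}\label{kuz}
\sum_{M\mid\gamma}\frac{S(m,n;\gamma)}\gamma\,\phi\Big(\frac{4\pi\sqrt{mn}}\gamma\Big)=\sum_{F\in\mc B(M)}\hat\phi(\nu_F)\rho_F(m)\ol{\rho_F(n)}
\end{equation}
for $m,n\ge1$. Here $\phi\in C^2[0,\infty)$ satisfies $\phi(0)=0$ and $\phi^{(j)}(x)\ll(1+x)^{-\alpha}$ for $j\le2$ and some $\alpha>2$. The transform is
\begin{align*}
\hat\phi(\nu)&=i^{\nu+1}\int_0^\infty J_\nu(x)\phi(x)\frac{dx}x\qquad(\nu=1,3,5,\dots),\\
\hat\phi(2it)&=\frac i{2\sinh\pi t}\int_0^\infty\big(J_{2it}(x)-J_{-2it}(x)\big)\phi(x)\frac{dx}x .
\end{align*}
If $\mc B_k(M)$ is the part of $\mc B(M)$ of weight $k$, the Petersson formula reads
\begin{equation}\label{pet}
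\begin{split}
\Delta_M(m,n)&:=\frac\pi{k-1}\sum_{F\in\mc B_k(M)}\rho_F(m)\ol{\rho_F(n)}\\
&=\delta_{m,n}+2\pi i^{-k}\sum_{M\mid\gamma}\frac{S(m,n;\gamma)}\gamma J_{k-1}\Big(\frac{4\pi\sqrt{mn}}\gamma\Big).
\end{split}
\end{equation}

\section{The $h$-functions}

Let $\phi_{a,b}(x)=J_a(x)x^{-b}$ and
\begin{equation}\label{hdef}
h_{a,b}(\nu)=\frac{\Gamma(b+1)}{2^{b+1}\pi}\cos\Big(\frac{\pi(a-b)}2\Big)\prod_\pm\frac{\Gamma\big(\frac{a-b\pm\nu}2\big)}{\Gamma\big(\frac{a+b+2\pm\nu}2\big)} .
\end{equation}

\begin{proposition}\label{hprop}
Suppose that $\re b>0$ and $\re(a-b)>\hf$. Then \eqref{kuz} holds for $\phi=\phi_{a,b}$, with $\hat\phi=h_{a,b}$. If $a$ is real and fixed and $\re b$ lies in a compact subset of $(0,a-\hf)$, then $h_{a,b}(\nu_g)$ is holomorphic in $b$ and
\begin{equation}\label{hbound}
h_{a,b}(\nu_g)\ll\br b^B\br{\nu_g}^{-2-2\re b}.
\end{equation}
Moreover, there is a constant $C>0$ such that for every $g$,
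\begin{equation}\label{hpos}
H(\nu_g):=h_{5,\eta}(\nu_g)+C\,\delta_{\nu_g,5}\gg\br{\nu_g}^{-2-2\eta}.
\end{equation}
\end{proposition}

\begin{proof}
The Weber--Schafheitlin integral \cite[6.574(2)]{GR} is
\begin{equation}\label{WS}
\int_0^\infty J_\nu(x)\phi_{a,b}(x)\frac{dx}x=\frac{2^{-b-1}\Gamma(b+1)\Gamma(\frac{\nu+a-b}2)}{\Gamma(\frac{a+b+2-\nu}2)\Gamma(\frac{a+b+2+\nu}2)\Gamma(\frac{\nu-a+b+2}2)}.
\end{equation}
Apply the reflection formula to the last gamma function. The integral becomes \eqref{hdef} with the cosine replaced by $\sin\frac\pi2(a-b-\nu)$. The other factors of \eqref{hdef} are even in $\nu$, so both definitions of $\hat\phi$ give $h_{a,b}$.

Write $b=\beta+iy$, and first let $\nu=2it$. In \eqref{hdef} the imaginary parts of the arguments in the numerator are the negatives of those in the denominator. The exponential factors in Stirling's formula therefore cancel, and the product is $\ll(\br{t-y/2}\br{t+y/2})^{-1-\beta}$. The remaining factors grow polynomially in $y$.

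Next let $\nu$ be an odd integer. If $\nu\le a+\beta+1$, Stirling's formula shows that \eqref{WS} grows polynomially in $y$. For larger $\nu$, apply the reflection formula to the first gamma function in the denominator of \eqref{WS}. What remains is a sine, the factor $2^{-b-1}\Gamma(b+1)/\pi$, and two quotients of gamma functions that are each $\ll\br\nu^{-1-\beta}$. This proves \eqref{hbound}. The same computation gives the bound locally uniformly in complex $(a,b)$.

Consequently, by \eqref{basis} and \eqref{count}, the right side of \eqref{kuz} is holomorphic in the convex region $\re b>0$, $\re(a-b)>\hf$. So is the left side, by Weil's bound. The two sides agree when $\re b>2$ and $\re(a-b)>3$, hence throughout the region.

Finally take $a=5$ and $b=\eta$. The cosine equals $\sin(\pi\eta/2)>0$. The product in \eqref{hdef} is positive for Maass forms, for Eisenstein series and for $\nu=1,3$. For odd $\nu\ge7$ the numbers $\Gamma(\frac{5-\eta-\nu}2)$ and $\Gamma(\frac{7+\eta-\nu}2)$ have the same sign, so it is positive there too. Stirling's formula gives the order of magnitude, and \eqref{hpos} follows.
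\end{proof}

\section{Exchanging the Level and the Modulus}

\begin{proposition}\label{swap}
Let $\Psi\in C_c^\infty(0,\infty)$, $Y>0$ and $r,m,n\ge1$. Suppose that $b\ge0$, $\sigma>1$ and $a-b-\sigma>\hf$. Then
\begin{multline*}
\sum_{r\mid M}\Psi\Big(\frac MY\Big)\sum_{M\mid\gamma}\frac{S(m,n;\gamma)}\gamma\phi_{a,b}\Big(\frac{4\pi\sqrt{mn}}\gamma\Big)\\
=\int_{(-\sigma)}\wt\Psi(w)\Big(\frac Y{4\pi\sqrt{mn}}\Big)^w\sum_{c\ge1}c^w\sum_{F\in\mc B(rc)}h_{a,b-w}(\nu_F)\rho_F(m)\ol{\rho_F(n)}\,\frac{dw}{2\pi i},
\end{multline*}
and the right side converges absolutely.
\end{proposition}

\begin{proof}
Write $\gamma=cM$ and $x=4\pi\sqrt{mn}/\gamma$. Then
\[
\Psi\Big(\frac MY\Big)\phi_{a,b}(x)=\int_{(-\sigma)}\wt\Psi(w)\Big(\frac{cY}{4\pi\sqrt{mn}}\Big)^w\phi_{a,b-w}(x)\frac{dw}{2\pi i}.
\]
For fixed $c$ the modulus $\gamma$ runs over all multiples of $rc$. As $\phi_{a,b-w}(x)\ll x^{a-b-\sigma}$, Weil's bound allows us to bring the sums over $c$ and $\gamma$ inside the integral. Now apply Proposition \ref{hprop} at level $rc$. By \eqref{basis}, \eqref{count} and \eqref{hbound}, the sum of absolute values over $F$ is $O_{m,n,r}(c^\vep\br w^B)$. This gives absolute convergence.
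\end{proof}

\chapter{The Dirichlet Series $D_F(s)$}

\section{The Local Factors}

In this chapter $J$ is $2$ or $3$, the forms $f_1,\dots,f_J$ have eigenvalues $A_i(n)$, and $s=(s_1,\dots,s_J)$. Put
\[
A(n;s)=\sum_{n_1\cdots n_J=n}\ \prod_iA_i(n_i)n_i^{-s_i}.
\]
Let $U_j$ be the Chebyshev polynomials, so that $\lambda_g(p^j)=U_j(\lambda_g(p))$ for $p\nmid q_g$. We set $U_{-1}=0$ and recall that
\begin{equation}\label{CG}
U_aU_b=\sum_{0\le m\le\min(a,b)}U_{a+b-2m}.
\end{equation}
For a prime $p$, define $a_j=a_{p,j}=A(p^j;s)$. Define $c_j=c_{p,j}$ by expanding the unramified Euler factor:
\[
\prod_iL_p(s_i,f_i\times g)=\sum_{j\ge0}c_jU_j(\lambda_g(p))\qquad(p\nmid q_g).
\]
We also put
\[
S(s)=\prod_pS_p=\prod_i\zeta(2s_i)\prod_{i<j}L(s_i+s_j,f_i\times f_j).
\]

\begin{lemma}\label{local}
If $\re s_i\ge\sigma\ge\frac38$ for all $i$, then
\begin{gather*}
a_j\ll(j+1)^5p^{-j\sigma},\qquad c_j-a_j\ll(j+1)^Bp^{-(j+2)\sigma},\\
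S_p^{\pm1}=1+O(p^{-2\sigma}),\qquad c_0=S_p+O(p^{-4\sigma}).
\end{gather*}
\end{lemma}

\begin{proof}
The estimates for $a_j$ and $S_p$ follow from Deligne's bound. By \eqref{RS}, the Euler factor is
\[
\prod_i(1-p^{-2s_i})^{-1}\sum_{j_1,\dots,j_J\ge0}\ \prod_iA_i(p^{j_i})p^{-j_is_i}U_{j_i}.
\]
By \eqref{CG}, $\prod U_{j_i}$ equals $U_{\sum j_i}$ plus at most $\prod(j_i+1)$ terms whose indices are smaller by a positive even number. This gives the estimate for $c_j-a_j$. It also gives
\[
c_0=1+\sum_ip^{-2s_i}+\sum_{i<j}A_i(p)A_j(p)p^{-s_i-s_j}+O(p^{-4\sigma}),
\]
and $S_p$ has the same expansion.
\end{proof}

\section{Continuing $D_F(s)$}

For $F\in\mc B(M)$ and positive integers $m,d,\ell$ with $\ell\mid d^\infty$, let
\[
D_F(s;m,d,\ell)=\sum_{(n_1\cdots n_J,d)=1}\rho_F(n_1\cdots n_J\ell)\prod_i\frac{A_i(mn_i)}{n_i^{s_i}}.
\]
This converges absolutely when $\re s_i\ge2$.

\begin{proposition}\label{cont}
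If $F$ lies in the oldclass of $g$, then
\[
D_F(s;m,d,\ell)=R_F(s)\prod_iL(s_i,f_i\times g),
\]
where $R_F$ is holomorphic for $\re s_i>\hf$. For $\re s_i\ge\hf+\eta$ we have
\[
R_F(s)\ll(Mmd\ell\br{\nu_g})^\vep(\ell/M)^{1/2}.
\]
If $g$ is holomorphic and $(\ell,M)=1$, the factor $\ell^{1/2}$ may be omitted.
\end{proposition}

\begin{proof}
Insert \eqref{basis}. For each $e\mid M$ the resulting series is an Euler product. We compare it with $\prod_iL(s_i,f_i\times g)$, whose local factors have bounded reciprocals. Let $v=v_p(e)$.

If $p\nmid Mmd$, the local factor is $\sum a_j\lambda_g(p^j)$. By Lemma \ref{local} it differs from $\sum c_j\lambda_g(p^j)$ by $O(p^{-1-2\eta})$. The product of the quotients over these primes is therefore holomorphic and bounded.

If $p\mid Mm$ and $p\nmid d$, only terms with $p^v\mid n_1\cdots n_J$ occur. The local factor is then
\[
\ll(v_p(m)+1)^3(v+1)^5p^{-v/2},
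\]
and this absorbs the factor $p^{v/2}$ coming from $\xi_F(e)$.

If $p\mid d$, the local factor vanishes unless $v\le v_p(\ell)$. In that case it equals $\lambda_g(p^{v_p(\ell)-v})\prod_iA_i(p^{v_p(m)})$. Together with $p^{v/2}$, this is at most $p^{v_p(\ell)/2}$ times divisor functions. If $g$ is holomorphic and $p\nmid M$, only the divisor functions remain.

Multiplying these bounds and summing over $e$ proves the proposition.
\end{proof}

\chapter{The Fourth Moment}

\section{Admissible Exponents}

This chapter proves the following bound, in which $f$ is any one of the $f_i$.

\begin{proposition}\label{fourth}
If $\re s=\hf$ or $\re s=\hf+\eta$, then
\[
\sum_{\mc C_g\le Q}\mc C_g^{-1}|L(s,f\times g)|^4\ll Q^{1+\vep}\br s^B.
\]
\end{proposition}

Call $\sigma\ge1$ \emph{admissible} if, for some $B$, the left side is $O(Q^\sigma\br s^B)$ for all $Q\ge1$ and all $s$ with $\re s=\hf$. The convexity bound and \eqref{count} show that $3+\vep$ is admissible.

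The bound for an admissible $\sigma$ also holds on $\re s=\hf+\eta$. Indeed, for $g\ne f$ and large $N$, Cauchy's formula in the right half-plane gives
\[
L(s,f\times g)=-\int_{(1/2)}\frac{L(z,f\times g)}{(z-s)(1+z-s)^N}\frac{dz}{2\pi i},
\]
and we apply Minkowski's inequality. The single term $g=f$ is $O(\br s^B)$. Summing dyadically, we obtain
\begin{equation}\label{adm}
\sum_g\mc C_g^{-1-\sigma-\eta/2}|L(s,f\times g)|^4\ll\br s^B\qquad(\re s=\hf+\eta).
\end{equation}

From now on $s=\hf+it$ and $T=\br t$.

\begin{lemma}\label{eis}
The Eisenstein series contribute $O(Q^{1+\vep}T^B)$ to the sum in Proposition \ref{fourth}.
\end{lemma}

\begin{proof}
Consider $g=(\chi,y)$ with $c_\chi\asymp R$ and $\br y\asymp Y$, so that $\mc C_g\asymp(RY)^2\ll Q$. We have
\[
|L(s,f\times g)|^4\le|L(s+iy,f\otimes\chi)|^8+|L(s-iy,f\otimes\ol\chi)|^8.
\]
The $L$-functions on the right have analytic conductor $\ll(RYT)^2$. The convexity bound for four of the eight factors gives $(RYT)^{2+\vep}$. The other four form the squared absolute value of $L^2$, which the approximate functional equation expresses by Dirichlet polynomials of length $(RYT)^{2+\vep}$. By the hybrid large sieve \cite[Theorem 7.17]{IK}, their sum over $\chi$ and integral over $y$ is $\ll(RYT)^{2+\vep}$. After division by $\mc C_g$, this range contributes $O((RY)^{2+\vep}T^B)$.
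\end{proof}

\section{Reduction to Dirichlet Polynomials}

Let $g\ne f$ be cuspidal with $\mc C_g\le Q$, and put $X=(QT^2)^{1+\eta}$. The completed function
\[
\Lambda(z)=q_g^zL_\infty(\hf+z,f\times g)L(\hf+z,f\times g)
\]
is entire and satisfies $\Lambda(-z)=\epsilon\Lambda(z)$ with $\epsilon=\pm1$. If $\mc P$ is an even polynomial with $\mc P(it)=1$, then
\[
\Lambda(it)=\int_{(2)}\mc P(z)\Lambda(z)\Big(\frac{e^{(z-it)^2}}{z-it}+\epsilon\frac{e^{(z+it)^2}}{z+it}\Big)\frac{dz}{2\pi i}.
\]
Use this with $\mc P=1$ in a variable $z_1$. Inside that integral, use it again with $\mc P(z_2)=(z_1^2-z_2^2)/(z_1^2+t^2)$. We get
\begin{equation}\label{afe2}
L(s,f\times g)^2=\iint_{(2)(2)}(z_1-z_2)K_g(z)\prod_{i=1}^2\sum_{n_i}\frac{A(n_i)\lambda_g(n_i)}{n_i^{1/2+z_i}}\,dz.
\end{equation}
The kernel $K_g$ contains the factors $\zeta^{(q_g)}(1+2z_i)$ and is holomorphic for $\re z_i>0$. On fixed lines in this region, Stirling's formula (as in \cite[Proposition 5.4]{IK}) gives
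\begin{equation}\label{Kbound}
K_g(z)\ll T\,(QT^2)^{\re(z_1+z_2)}\prod_ie^{-(|\im z_i|-|t|)^2/2}.
\end{equation}

We wish to keep the factor $z_1-z_2$ through a dyadic decomposition. Let $\partial=x_2\frac\partial{\partial x_2}-x_1\frac\partial{\partial x_1}$, so that $\partial(x_1^{-z_1}x_2^{-z_2})=(z_1-z_2)x_1^{-z_1}x_2^{-z_2}$. Choose $W\in C_c^\infty(\hf,2)$ with $\sum_{N=2^j\ge1}W(x/N)=1$ in a neighborhood of $[1,\infty)$. Then $(z_1-z_2)n_1^{-z_1}n_2^{-z_2}$ is the sum over $N_1,N_2$ of $V(n_1,n_2)$, where
\begin{align}
V(x_1,x_2)&=\partial\big[x_1^{-z_1}x_2^{-z_2}W(x_1/N_1)W(x_2/N_2)\big]\notag\\
&=\iint(v_1-v_2)\prod_i\wt W(v_i-z_i)N_i^{v_i-z_i}x_i^{-v_i}\frac{dv_i}{2\pi i}.\label{V}
\end{align}
The terms of \eqref{afe2} with some $N_i>X$ contribute $O(1)$, as we see by moving $z_i$ far to the right. In the other terms we move to $\re z_1=\re z_2=\eta$. By the Hecke relation, the sum over $n_1,n_2$ is at most
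\[
\sum_{m\le2X}\frac1m\Big|\sum_nb_m(n)\lambda_g(n)\Big|
\]
in absolute value, where
\[
b_m(n)=n^{-1/2}\sum_{n_1n_2=n}A(mn_1)A(mn_2)V(mn_1,mn_2).
\]
These coefficients do not depend on $g$, and $\sum_n|b_m(n)|^2\ll X^\vep\br z^2$. By \eqref{count}, \eqref{Kbound} and Cauchy--Schwarz, it remains to estimate
\[
\Sigma=\sum_{\substack{g\text{ cuspidal}\\ \mc C_g\le Q}}\mc C_g^{-1}\Big|\sum_nb_m(n)\lambda_g(n)\Big|^2
\]
uniformly in $m$, $N_1$ and $N_2$, with polynomial dependence on $z$. The reduction costs a factor $X^{O(\eta)}T^B$ and an additional term $O(Q^{1+\vep})$.

\section{The Recursion}

\begin{lemma}\label{rec}
If $\sigma\le4$ is admissible and $Q\le R\le Q^2$, then
\[
\Sigma\ll X^{O(\eta)}\br z^B\big(R+X+(X^2/R)^\sigma\big).
\]
\end{lemma}

\begin{proof}
Choose $\Psi\in C_c^\infty(0,\infty)$ with $\Psi\ge0$, and $\Psi\ge1$ on $[1,2]$. For $q_g\le R$ we have $\sum_{q_g\mid M}\Psi(M/R)M^{-1}\gg q_g^{-1}$. Hence \eqref{lower} and \eqref{hpos} give
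\[
\Sigma\ll X^{O(\eta)}\sum_M\Psi\Big(\frac MR\Big)\sum_{F\in\mc B(M)}H(\nu_F)\Big|\sum_nb_m(n)\rho_F(n)\Big|^2 .
\]
Apply Proposition \ref{hprop} to the part $h_{5,\eta}$ of $H$. Apply the Petersson formula of weight $6$ to the part $C\delta_{\nu,5}$. The diagonal term is $O(RX^\vep\br z^2)$. The Kloosterman terms have the test functions $\phi_{5,\beta}$ with $\beta\in\{\eta,0\}$. By Proposition \ref{swap}, each is a constant multiple of
\begin{equation}\label{dual4}
\int_{(-\sigma-\eta)}\wt\Psi(w)\Big(\frac R{4\pi}\Big)^w\sum_cc^w\sum_{F\in\mc B(c)}h_{5,\beta-w}(\nu_F)\,Y_F(w)\ol{Y_F(\ol w)}\,dw,
\end{equation}
where $Y_F(w)=\sum_nb_m(n)n^{-w/2}\rho_F(n)$ is entire. We use Chapter 3 with $J=2$ and $f_1=f_2=f$. Put $s_i'=\hf+v_i+\frac w2$. By \eqref{V}, on lines far to the right,
\[
Y_F(w)=\iint(v_1-v_2)D_F(s';m,1,1)\prod_i\wt W(v_i-z_i)N_i^{v_i-z_i}m^{-v_i}\frac{dv_i}{2\pi i}.
\]

Suppose first that $F$ lies in the oldclass of some $g\ne f$. By Proposition \ref{cont} we may move to $\re s_i'=\hf+\eta$, where $\re(v_i-z_i)=(\sigma+\eta)/2$. By \eqref{hbound}, the contribution of these $F$ to \eqref{dual4} is bounded by $X^\vep(X^2/R)^{\sigma+\eta}\br z^B$ times an average of
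\[
\sum_cc^{-1-\sigma-\eta+\vep}\sum_{q_g\mid c}\br{\nu_g}^{-2-2\sigma-2\eta+\vep}|L(s_i',f\times g)|^4 .
\]
The average is over $w$, $v_1$ and $v_2$, against a weight that decays rapidly in $w$ and $v_i-z_i$. Summing over $c$ first gives the left side of \eqref{adm}. So these $F$ contribute $O(X^{O(\eta)}\br z^B(X^2/R)^\sigma)$.

Now let $F$ lie in the oldclass of $f$. In each such term of \eqref{dual4} we move $w$ to the line $\re w=-\eta$. Writing $L(s)=L(s,f\times f)$, we have
\[
(v_1-v_2)L(s_1')L(s_2')=\big[(s_1'-1)L(s_1')\big]L(s_2')-L(s_1')\big[(s_2'-1)L(s_2')\big].
\]
The bracketed factors are entire. In each of the two terms we move the bracketed variable to real part $\hf+\eta$ and the other variable to real part $1+\eta$. This gives
\[
Y_F(w)\ll X^{1/2+O(\eta)}c^{-1/2+\vep}\br z^B\br w^B.
\]
There are at most $\tau(c)$ such $F$ for each $c$, and $\sum c^{-1-\eta+\vep}$ converges. So they contribute $O(X^{1+O(\eta)}\br z^B)$.
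\end{proof}

\begin{proof}[Proof of Proposition \ref{fourth}]
Let $\sigma\le4$ be admissible, and take $R=Q^{2\sigma/(1+\sigma)}$ in Lemma \ref{rec}. Together with Lemma \ref{eis} and the previous section, this shows that $2\sigma/(1+\sigma)+\vep$ is admissible, since $\eta$ may be taken arbitrarily small. As $2\sigma/(1+\sigma)<\sigma$ for $\sigma>1$, the infimum of the admissible exponents is $1$. We have already seen that the bound passes to the line $\re s=\hf+\eta$.
\end{proof}

\chapter{Evaluating the Third Moment}

\section{Removing the Oldforms}

We now take $J=3$ and assume that $Q$ is large. Write $s_i=\hf+u_i$ and $U=u_1+u_2+u_3$. If $f_i$ has weight $k_i$ and $g\in H_k^*(q)$ with $q>1$, then $q^sL_{\infty,i}(s)L(s,f_i\times g)$ is entire and invariant under $s\mapsto1-s$ \cite[\S4]{KMV}. Here
\[
L_{\infty,i}(s)=(2\pi)^{-2s}\Gamma\big(s+\tfrac{k+k_i}2-1\big)\Gamma\big(s+\tfrac{|k-k_i|}2\big).
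\]
Define $\mc V(u)=\prod_{i<j}(u_i^2-u_j^2)$ and
\[
G(u)=\frac{8\,\mc V(u)}{u_1^5u_2^3u_3}\prod_i(1-4u_i^2)e^{u_i^2}\frac{L_{\infty,i}(\hf+u_i)}{L_{\infty,i}(\hf)}.
\]
Then
\[
\prod_iL(\hf,f_i\times g)=\iiint_{(\eta)}G(u)q^U\prod_iL(s_i,f_i\times g)\frac{du}{(2\pi i)^3}.
\]
Indeed, the integrand is odd in each variable, so the integral is one eighth of the residue at the origin. This residue is $8\prod_iL(\hf,f_i\times g)$, because $\mc V$ is homogeneous of degree six and contains $u_1^4u_2^2$ with coefficient $1$. With $\Phi_U(y)=y^U\Phi(y)$, we obtain
\begin{equation}\label{MZ}
\mc M(Q)=\iiint_{(\eta)}G(u)Q^U\mc Z(s)\frac{du}{(2\pi i)^3},
\end{equation}
where
\[
\mc Z(s)=\sum_q\mu^2(q)\Phi_U\Big(\frac qQ\Big)\sum_{g\in H_k^*(q)}\omega_g\prod_iL(s_i,f_i\times g).
\]

To apply the Petersson formula we must pass from newforms to the full space. For $\ell\mid d^\infty$ put
\begin{equation}\label{ZM}
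Z_M(s;d,\ell)=\sum_{(n,d)=1}A(n;s)\Delta_M(n\ell,1)=\frac\pi{k-1}\sum_{F\in\mc B_k(M)}\ol{\rho_F(1)}D_F(s;1,d,\ell).
\end{equation}
By Proposition \ref{cont}, this continues to $\re s_i>\hf$ with at most simple poles at $s_i=1$. Let $\bd=(d_1,d_2,d_3,d_4)$ run over quadruples of squarefree integers with $(d_1,d_4)=(d_2d_3,d_1d_4)=1$. We write $|\bd|=d_1d_2d_3d_4$, and square brackets denote least common multiples.

\begin{proposition}\label{sieve}
For $\re s_i>\hf$ and $s_i\ne1$,
\begin{equation}\label{sieved}
\mc Z(s)=S(s)\sum_{\bd}\sum_{\ell\mid(d_1d_4)^\infty}\mf a(\bd,\ell;s)\sum_{\substack{[d_2,d_3^2]\mid M\\(M,d_1d_4)=1}}\Phi_U\Big(\frac{d_4M}Q\Big)Z_M(s;d_1d_4,\ell).
\end{equation}
The coefficients are holomorphic in this region and satisfy
\begin{equation}\label{abound}
\mf a(\bd,\ell;s)\ll(|\bd|\ell)^\vep(d_1d_2d_4)^{-1}[d_1,\ell]^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
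Let $M$ be squarefree, and let $g$ be a newform of weight $k$ with $q_g\mid M$. The orthonormal basis of Iwaniec, Luo and Sarnak \cite[Proposition 2.6]{ILS} shows that the oldclass of $g$ contributes
\[
\omega_g\prod_{p\mid M/q_g}K_{p,v_p(n)}(\lambda_g(p))\prod_{p\nmid M/q_g}\lambda_g(p^{v_p(n)})
\]
to $\Delta_M(n,1)$, where
\begin{equation}\label{Kpj}
K_{p,j}=\frac{U_j-\frac p{p+1}U_1U_{j-1}}{(p+1)\big(1-\frac{p}{(p+1)^2}U_1^2\big)}=\frac1p\Big(U_j-\frac p{p+1}U_1U_{j-1}\Big)\sum_{m\ge0}\frac{U_{2m}}{p^m}.
\end{equation}
Define $\kappa_{p,j}$ by $\sum_ja_{p,j}K_{p,j}=\sum_j\kappa_{p,j}U_j$, and put $r_{p,j}=c_{p,j}/S_p-a_{p,j}$. For $\re s_i\ge\hf$, Lemma \ref{local} and \eqref{CG} give
\begin{equation}\label{krbound}
\kappa_{p,j}\ll(j+1)^Bp^{-1-j/2},\qquad r_{p,j}\ll(j+1)^Bp^{-1-\max(j,1)/2}.
\end{equation}

Suppose for the moment that $\re s_i\ge2$. For a squarefree $q=LM$, let
\[
b_{L,M}(n)=\prod_{p\nmid q}c_{p,v_p(n)}\prod_{p\mid M}a_{p,v_p(n)}\prod_{p\mid L}\kappa_{p,v_p(n)}.
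\]
We claim that
\begin{equation}\label{new}
\sum_{g\in H_k^*(q)}\omega_g\prod_iL(s_i,f_i\times g)=\sum_{LM=q}\mu(L)\sum_nb_{L,M}(n)\Delta_M(n,1).
\end{equation}
Consider a newform $g$ with $q_g\mid M$. Its contribution to the inner sum is $\omega_g$ times an Euler product. The factor at $p\mid q/q_g$ is $\sum_ja_{p,j}K_{p,j}(\lambda_g(p))$, whether $p$ divides $L$ or $M$. At every other prime the factor is $\prod_iL_p(s_i,f_i\times g)$. The contribution is thus independent of $L$, and the sum of $\mu(L)$ over $L\mid q/q_g$ leaves only $q_g=q$. This proves \eqref{new}.

Now take out the factor $S(s)$ from $b_{L,M}(n)$. The local factors become
\[
a_{p,j}+r_{p,j}\ \ (p\nmid q),\qquad a_{p,j}+(S_p^{-1}-1)a_{p,j}\ \ (p\mid M),\qquad\kappa_{p,j}/S_p\ \ (p\mid L).
\]
Multiply out. Let $d_1$ and $d_2$ collect the primes of the first and second kinds at which the second summand is chosen, and put $d_4=L$. Finally insert $\mu^2(M)=\sum_{d_3^2\mid M}\mu(d_3)$. This gives \eqref{sieved} with
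\[
\mf a(\bd,\ell;s)=\mu(d_3)\mu(d_4)\prod_{p\mid d_1}r_{p,v_p(\ell)}\prod_{p\mid d_2}(S_p^{-1}-1)\prod_{p\mid d_4}\frac{\kappa_{p,v_p(\ell)}}{S_p}.
\]
The bound \eqref{abound} follows from \eqref{krbound}. Only the sums over $d_1$ and $\ell$ in \eqref{sieved} are infinite. By \eqref{abound} and Proposition \ref{cont} they converge locally uniformly for $\re s_i>\hf$, $s_i\ne1$, so the identity continues to that region.
\end{proof}

\section{Truncating the Sieve}

Let $D=Q^{1/5}$. We call the pair $(\bd,\ell)$ \emph{small} if $|\bd|\le D$ and $\ell\le D^{1/2}$.

\begin{proposition}\label{tail}
For $\re s_i=\hf+\eta$, the pairs that are not small contribute $O(Q^{1+\vep}D^{-1/4}\br s^B)$ to \eqref{sieved}. The same is true if $Z_M(s;d_1d_4,\ell)$ is replaced by $\delta_{\ell,1}$.
\end{proposition}

\begin{proof}
The factor $S(s)$ is bounded on these lines. By Proposition \ref{cont},
\[
Z_M(s;d_1d_4,\ell)\ll(M|\bd|\ell)^\vep\,\mf m(M),\qquad\mf m(M)=1+\frac1M\sum_{q_g\mid M}\prod_i|L(s_i,f_i\times g)|,
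\]
where $g$ runs over newforms of weight $k$. The same bound holds for $\delta_{\ell,1}$. By H\"older's inequality and \eqref{count},
\[
\mf m(M)^{4/3}\ll1+M^{-1+\vep}\sum_{q_g\mid M}\sum_i|L(s_i,f_i\times g)|^4.
\]
Proposition \ref{fourth} therefore gives $\sum_{M\le Y}\mf m(M)^{4/3}\ll Y^{1+\vep}\br s^B$. Let $\varrho(M)^2$ be the largest square dividing $M$. Since $\sum_{M\le Y}\varrho(M)\ll Y^{1+\vep}$, another use of H\"older's inequality yields
\begin{equation}\label{rho}
\sum_{M\le Y}\varrho(M)^{1/4}\mf m(M)\ll Y^{1+\vep}\br s^B.
\end{equation}

For the terms with $|\bd|>D$, insert the factor $(|\bd|/D)^{1/4}$ and sum over $\ell$ using \eqref{abound}. The sum over $d_1$ is then $\sum d_1^{-5/4+\vep}$, which converges. The numbers $d_2$ and $d_3$ divide $M$, and $d_3\le\varrho(M)$. So these terms contribute
\[
\ll Q^\vep D^{-1/4}\sum_{d_4\ll Q}d_4^{-3/4}\sum_{M\ll Q/d_4}\varrho(M)^{1/4}\mf m(M)\ll Q^{1+\vep}D^{-1/4}\br s^B.
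\]
For $|\bd|\le D$, the sum of $\ell^{-1/2+\vep}$ over $\ell\mid(d_1d_4)^\infty$ with $\ell>D^{1/2}$ is $O(Q^\vep D^{-1/4})$. The remaining sums are $O(Q^{1+\vep}\br s^B)$ by \eqref{abound} and \eqref{rho}.
\end{proof}

\section{The Off-Diagonal Terms}

Insert the small pairs into \eqref{MZ} and move the contours to $\re u_i=\frac52$. The possible poles of $Z_M$ at $u_i=\hf$ are cancelled by the factors $1-4u_i^2$ of $G$. On the new contours the Dirichlet series \eqref{ZM} converges absolutely, and we apply \eqref{pet}. The diagonal term replaces $Z_M$ by $\delta_{\ell,1}$. Let $\mc O$ be the contribution of the Kloosterman sums.

\begin{proposition}\label{off}
We have $\mc O\ll Q^{1/2+O(\eta)}D^{9/4}$.
\end{proposition}

\begin{proof}
Detect the condition $(M,d_1d_4)=1$ by summing $\mu(e)$ over $e\mid(M,d_1d_4)$. Then $M$ runs over all multiples of $r=[d_2,d_3^2]e$. Apply Proposition \ref{swap} with $a=k-1$, $b=0$, $\sigma=1+\eta$ and $Y=Q/d_4$. This is allowed since $k\ge4$. As $A(n;s)n^{-w/2}=A(n;s')$ with $s_i'=s_i+\frac w2$, we find that $\mc O$ is a constant multiple of
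\begin{multline}\label{dual3}
\sum_{(\bd,\ell)\text{ small}}\ \sum_{e\mid d_1d_4}\mu(e)\sum_{c\ge1}\sum_{F\in\mc B(rc)}\ol{\rho_F(1)}\iiint_{(5/2)}\int_{(-1-\eta)}G(u)Q^US(s)\mf a(\bd,\ell;s)\\
\times\wt\Phi(w+U)\Big(\frac{cQ}{4\pi d_4\sqrt\ell}\Big)^wh_{k-1,-w}(\nu_F)D_F(s';1,d_1d_4,\ell)\,dw\,du.
\end{multline}
Everything converges absolutely, because $\re s_i'>2$. We move the contours in each term separately. The rapid decay of $G$ and $\wt\Phi$ absorbs all polynomial growth in $u$ and $w$.

Suppose that $F$ lies in the oldclass of some $g\notin\{f_1,f_2,f_3\}$. We move to $\re u_i=\hf+\frac32\eta$, so that $\re s_i'=\hf+\eta$, and cross no poles. Put $M=rc$. By \eqref{basis}, \eqref{hbound} and Proposition \ref{cont}, the term is bounded by an average over $u$ and $w$ of
\begin{equation}\label{term}
Q^{1/2+O(\eta)}\,rd_4\ell\,|\mf a(\bd,\ell;s)|\;M^{-2-\eta+\vep}\br{\nu_g}^{-4-2\eta+\vep}\prod_i|L(s_i',f_i\times g)|.
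\end{equation}
We first sum over the $(\bd,\ell,e)$ that give a fixed $r$. By \eqref{abound} and $r\le d_2d_3^2e$,
\[
rd_4\ell\,|\mf a(\bd,\ell;s)|\ll Q^\vep d_3^2\,\ell^{1/2}e/d_1 .
\]
Write $e=e_1e_4$ with $e_1\mid d_1$ and $e_4\mid d_4$. The numbers $d_2,d_3,e_1,e_4$ divide $r$, so there are $O(Q^\vep)$ choices for them. The three remaining sums are as follows.
\begin{itemize}
\item The sum of $\ell^{1/2}$ over $\ell\mid(d_1d_4)^\infty$ with $\ell\le D^{1/2}$ is $O(Q^\vep D^{1/4})$.
\item The sum of $e_1/d_1$ over multiples $d_1\le D$ of $e_1$ is $O(\log D)$.
\item The sum of $e_4$ over multiples $d_4\le D/d_3$ of $e_4$ is at most $D/d_3$.
\end{itemize}
Since $d_3\le D$, the total is $O(Q^\vep D^{9/4})$. For a given $M$ there are at most $\tau(M)$ values of $r$, and at most $\tau(M)$ forms $F$ for each $g$. Summing \eqref{term} over the multiples $M$ of $q_g$ therefore leaves
\[
Q^{1/2+O(\eta)}D^{9/4}\sum_g\mc C_g^{-2-\eta/2}\prod_i|L(s_i',f_i\times g)|.
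\]
The product is at most $1+\sum_i|L(s_i',f_i\times g)|^4$. So the last sum is $O(\br{s'}^B)$ by \eqref{count} and Proposition \ref{fourth}.

Now suppose that $g$ is one of the $f_i$, and let $I=\{i:f_i=g\}$. First move $w$ to $\re w=-\eta$. By Proposition \ref{cont}, $D_F(s';1,d_1d_4,\ell)\prod_{i\in I}(s_i'-1)$ is holomorphic for $\re s_i'>\hf$. We use the partial fraction expansion
\[
\prod_{i\in I}\frac1{s_i'-1}=\sum_{i\in I}\frac1{s_i'-1}\prod_{\substack{j\in I\\j\ne i}}\frac1{u_j-u_i}.
\]
The denominators $u_j-u_i$ are cancelled by the factor $\mc V(u)$ of $G$. The $i$-th term thus has only the pole $s_i'=1$. In that term we move to $\re s_i'=1+\eta$, and to $\re s_j'=\hf+\eta$ for both $j\ne i$. All the $u_j$ keep positive real part, and $\re U=\hf+O(\eta)$. The contribution of these $F$ is therefore
\[
\ll Q^{1/2+O(\eta)}\sum_{(\bd,\ell)\text{ small}}\ \sum_{e\mid d_1d_4}\frac1{d_1d_2d_4}\sum_cc^{-\eta}(rc)^{-1+\vep}\ll Q^{1/2+O(\eta)},
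\]
where we used $r\ge d_3^2$.
\end{proof}

\section{Asymptotic Growth of the Moment}

It remains to evaluate the diagonal term. Move its contours back to $\re u_i=\eta$, and restore the pairs that are not small by the second statement of Proposition \ref{tail}. The expansion that led from \eqref{new} to \eqref{sieved} is an identity for the coefficients $b_{L,M}(n)$. Reversing it, we see that the diagonal term is \eqref{MZ} with $\mc Z(s)$ replaced by
\begin{align}
\mc Z_0(s)&=\sum_q\mu^2(q)\Phi_U\Big(\frac qQ\Big)\sum_{LM=q}\mu(L)b_{L,M}(1)\notag\\
&=\sum_q\mu^2(q)\Phi_U\Big(\frac qQ\Big)\prod_{p\nmid q}c_{p,0}\prod_{p\mid q}(1-\kappa_{p,0}).\label{Z0}
\end{align}
With $D=Q^{1/5}$, the errors in Propositions \ref{tail} and \ref{off} are both $O(Q^{19/20+O(\eta)})$.

By \eqref{Kpj} and \eqref{CG}, the coefficient of $U_0$ in $K_{p,j}$ is $1/p$ for $j=0$. It is zero for odd $j$, and it is $-(1-1/p)p^{-j/2}$ for even $j\ge2$. Hence
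\[
1-\kappa_{p,0}=\Big(1-\frac1p\Big)B_p,\qquad B_p=\sum_{j\text{ even}}a_{p,j}p^{-j/2}.
\]
The Dirichlet series in $q^{-z}$ attached to \eqref{Z0} is therefore $\zeta(z)S(s)E(s,z)$, where
\[
E(s,z)=\prod_p(1-p^{-z})S_p^{-1}\big(c_{p,0}+p^{-z}(1-p^{-1})B_p\big).
\]
By Lemma \ref{local}, this product converges absolutely and is bounded for $\re s_i\ge\frac38$ and $\re z\ge\frac34$.

Let $E$ be its value at $s_i=\hf$, $z=1$. At this point $c_{p,0}$ is the Sato--Tate average of $\prod_iL_p(\hf,f_i\times g)$. Likewise $B_p$ is the average of the corresponding ramified factors for $\lambda_g(p)=\pm p^{-1/2}$. These factors and $S_p$ are positive, so $E>0$.

By Mellin inversion, the diagonal term equals
\[
\iiint_{(\eta)}\int_{(2)}G(u)S(s)E(s,z)\zeta(z)\wt\Phi(z+U)Q^{z+U}\frac{dz\,du}{(2\pi i)^4}.
\]
Move $z$ to $\re z=\frac34$, collecting the residue at $z=1$. The poles of $L(1+u_i+u_j,f_i\times f_j)$ are cancelled by $\mc V(u)$. So the only poles of $G(u)S(s)$ with all $\re u_i\ge-\frac18$ lie on the planes $u_i=0$. Move the $u_i$ to $\re u_i=-\frac18$ one at a time. The integrals left behind are $O(Q^{7/8+O(\eta)})$, and the residue is $Q\,P(\log Q)$, where
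\begin{equation}\label{poly}
P(x)=\operatorname*{Res}_{u_1=u_2=u_3=0}G(u)S(s)E(s,1)\wt\Phi(1+U)e^{Ux}.
\end{equation}

To find the leading term, order the forms so that $f_1=f_2$ if any two of them coincide. Since $\zeta(1+2u_i)\sim1/(2u_i)$, the term of highest degree in \eqref{poly} is $\wt\Phi(1)E\prod_{i<j}L^*(1,f_i\times f_j)$ times the coefficient of $u_1^5u_2^3u_3$ in
\[
e^{Ux}\,\mc V(u)\prod_{\substack{i<j\\f_i=f_j}}(u_i+u_j)^{-1}.
\]
For three distinct forms this coefficient is $x^3$. For $f_1=f_2\ne f_3$ it is $(\frac12-\frac16)x^4=x^4/3$. For three equal forms the polynomial factor is $\prod_{i<j}(u_i-u_j)$, and the coefficient is
\[
\frac{(5-3)(5-1)(3-1)}{5!\,3!\,1!}\,x^6=\frac{x^6}{45}.
\]
As $\eta$ is arbitrarily small, we arrive at the main theorem.

\begin{theorem}\label{main}
Let $k\ge4$ be even, let $\Phi\in C_c^\infty(0,\infty)$, and let $f_1,f_2,f_3$ be holomorphic Hecke cusp eigenforms for $SL_2(\mathbb Z)$. For every $\vep>0$, the moment \eqref{moment} satisfies
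\[
\mc M(Q)=Q\,P(\log Q)+O\big(Q^{19/20+\vep}\big),
\]
with $P$ as in \eqref{poly}. According as there are three, two or one distinct forms among the $f_i$, put $(\kappa,\mf g)=(3,1)$, $(4,\frac13)$ or $(6,\frac1{45})$. Then $P$ has degree at most $\kappa$, and its coefficient of degree $\kappa$ is $\mf g\,E\,\wt\Phi(1)\prod_{i<j}L^*(1,f_i\times f_j)$, where $E>0$.
\end{theorem}

\begin{corollary}\label{nonvan}
For large $Q$, there are $\gg Q^{2-\vep}$ newforms $g$ of weight $k$ and squarefree level in $[Q,2Q]$ with $\prod_{i=1}^3L(\hf,f_i\times g)\ne0$.
\end{corollary}

\begin{proof}
Let $\mc N$ be the number of such forms, and choose a nonzero $\Phi\ge0$ supported in $[1,2]$. Rankin--Selberg $L$-functions do not vanish at $s=1$, so Theorem \ref{main} gives $|\mc M(Q)|\gg Q$. On the other hand $\omega_g\ll Q^{-1+\vep}$ by \eqref{basis}. H\"older's inequality and Proposition \ref{fourth} then give
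\[
|\mc M(Q)|\ll Q^{-1+\vep}\mc N^{1/4}(Q^{2+\vep})^{3/4}.
\]
Comparing the two bounds proves the corollary.
\end{proof}

\begin{thebibliography}{CFKRS}

\bibitem[BCL]{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.

\bibitem[BHM]{BHM} V. Blomer, G. Harcos and P. Michel, \emph{A Burgess-like subconvex bound for twisted $L$-functions}, Forum Math. 19 (2007).

\bibitem[BK]{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019).

\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. 25 (2015).

\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

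\bibitem[CI]{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).

\bibitem[CL]{CL} V. Chandee and X. Li, \emph{The second moment of $GL(4)\times GL(2)$ $L$-functions at special points}, Adv. Math. 365 (2020).

\bibitem[CLL]{CLL} V. Chandee, Y. Lee and X. Li, \emph{The $n$th centered moments of a large orthogonal family of automorphic $L$-functions}, arXiv:2510.07647.

\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003).

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

\bibitem[GR]{GR} I. S. Gradshteyn and I. M. Ryzhik, \emph{Table of Integrals, Series, and Products}, Academic Press.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).

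\bibitem[HLe]{HLee} J. Hoffstein and M. Lee, \emph{Second moments of Rankin--Selberg convolution and shifted Dirichlet series}, arXiv:2008.12040.

\bibitem[HLo]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

\bibitem[Hu]{Hu} T. A. Hulse, \emph{Triple Shifted Sums of Automorphic $L$-functions}, Ph.D. thesis, Brown University, 2013.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53, 2004.

\bibitem[ILS]{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).

\bibitem[Iw87]{Iw87} H. Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. 87 (1987).

\bibitem[Iw90]{Iw90} H. Iwaniec, \emph{Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta Arith. 56 (1990).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).

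\bibitem[KS]{KS} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).

\bibitem[PY]{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. 192 (2020).

\bibitem[So]{So} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000).

\bibitem[Yo11]{Y4} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. 173 (2011).

\bibitem[Yo13]{Y3} M. P. Young, \emph{The third moment of quadratic Dirichlet $L$-functions}, Selecta Math. 19 (2013).

\end{thebibliography}

\end{document}
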